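\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\OO{\mathcal{O}}
\def\HH{\mathcal{H}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Laurent maps on varieties and their entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14E05; Secondary 37F80, 13F60, 14C30}

\begin{abstract}
The degrees of the iterates of a rational map can grow at a transcendental rate. We show that this never happens if all iterates are given by Laurent polynomials in finitely many variables, whatever algebraic relations these variables satisfy. We deduce that the first dynamical degree of every dominant endomorphism of a complex quasi-projective variety is an algebraic integer, and in fact a weak Perron number. Thus the conjecture of M.~Bellon and C.-M.~Viallet, which fails for rational maps, holds for all regular ones.
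\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

This paper determines the possible exponential rates of degree growth for two classes of maps on arbitrary varieties: those which exhibit the Laurent phenomenon, and those which are defined everywhere. After a few definitions we state the main results, each preceded by an example.

All varieties are irreducible and defined over $\CC$. Let $f$ be a dominant rational self-map of a variety of dimension $d\geq1$. Choose an ample divisor $H$ on a smooth projective birational model, and put $\deg f=f^*H\cdot H^{d-1}$. Other choices of the model and of $H$, on the source or on the target, change this number by a bounded factor, and $\deg f^{n+n'}\leq C\deg f^n\deg f^{n'}$; see \cite{DS,Dang}. Hence the (first) \emph{dynamical degree}
\[
\lambda(f)=\lim_{n\to\infty}(\deg f^n)^{1/n}
\]
exists, and $\deg f^n\geq\lambda(f)^n/C$. Its logarithm is the \emph{algebraic entropy} of Bellon and Viallet \cite{BV}, who conjectured that $\lambda(f)$ is always an algebraic integer. This is false: $\lambda(f)$ can be transcendental, even for birational maps \cite{BDJ,BDJK}. A \emph{weak Perron number} is a real algebraic integer $\lambda\geq1$ whose Galois conjugates all have modulus at most~$\lambda$.

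\begin{example}[Recurrences with constraints]
S.~Fomin and A.~Zelevinsky \cite{FZ} proved that many recurrences
\[
y_{n+m}\,y_n=F(y_{n+1},\dots,y_{n+m-1}),
\]
and many compositions of involutions $x_i\mapsto P_i/x_i$, produce only Laurent polynomials in the initial data. The initial data are often subject to constraints preserved by the dynamics. For instance, the involutions attached to a quadratic form $P$ in \cite[Theorem~1.10]{FZ} act on each hypersurface $P(x)=c\,x_1\cdots x_m$. Constraints can cause new cancellations, and so change the growth of degrees.

This suggests the following definition. Let $X$ be a closed subvariety of the torus $(\CC^\times)^m$, with coordinates $x_1,\dots,x_m$. A dominant rational map $f:X\dashrightarrow X$ is a \emph{Laurent map} if every function $x_i\circ f^n$, $n\geq0$, is the restriction to $X$ of a Laurent polynomial. We do not require that $f$ come from a Laurent map of the ambient torus.
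\end{example}

\begin{theorem}
\label{th:laurent}
The dynamical degree of a Laurent map of $X$ is a weak Perron number. Its degree over $\QQ$ is bounded in terms of $X$ alone.
\end{theorem}

\begin{example}[Representation varieties]
An automorphism of a finitely generated group $\Gamma$ acts on $\operatorname{Hom}(\Gamma,SL_r(\CC))$, and a power of it preserves each irreducible component. These components are affine varieties about which, for general $\Gamma$, almost nothing is known. For free groups, the growth rate of word lengths under an automorphism is a weak Perron number, by the theory of train tracks \cite{BH}. The next theorem gives the same conclusion for the growth of degrees, for every group and every component.
\end{example}

\begin{theorem}
\label{th:regular}
Let $f:X\to X$ be a dominant morphism of a quasi-projective variety. Then $\lambda(f)$ is a weak Perron number. If $X$ is affine, then the degree of $\lambda(f)$ over $\QQ$ is bounded in terms of $X$ alone; consequently, the dynamical degrees of endomorphisms of $X$ form a closed discrete subset of $\RR$.
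\end{theorem}

Here $X$ may be singular, and $f$ need not be proper or invertible. Every weak Perron number occurs, already for automorphisms of affine spaces \cite{BvS}, so the theorem describes the set of dynamical degrees of regular maps exactly. It also shows that the maps of \cite{BDJ,BDJK} do not become regular on any quasi-projective model.

Both theorems come from a structural result. There are two reasons for a growth rate to be algebraic, and one of them always applies. By a \emph{degree function} on a field $K\supset\CC$ we mean a function $v:K^\times\to\RR$ such that $-v$ is a valuation trivial on $\CC$.

\begin{example}[Two cubic surfaces]
\label{ex:cubics}
The recurrence $y_{n+3}y_n=y_{n+1}^2+y_{n+2}^2$ acts on the Markov surface $y_0^2+y_1^2+y_2^2=3y_0y_1y_2$, where it takes the form $y_{n+3}=3y_{n+1}y_{n+2}-y_n$. Here $\lambda=(1+\sqrt5)/2$, and there is a degree function with $v(y_n)=\lambda^n$ for all $n\geq0$.

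The Cayley surface $x^2+y^2+z^2=xyz+4$ is the quotient of $(\CC^\times)^2$ by the involution $(u,w)\mapsto(u^{-1},w^{-1})$. The map $(u,w)\mapsto(uw^{-2},u^2w)$ descends to an endomorphism with $\lambda=\sqrt5$. It rotates the monomial degree functions through an irrational multiple of $\pi$, so no iterate preserves a ray of them. On the other hand, it multiplies the form $d\log u\wedge d\log w$ by $\lambda^2$.
\end{example}

\begin{theorem}
\label{th:dichotomy}
Let $f$ be a Laurent map of a smooth variety $X$, and let $\lambda=\lambda(f)$. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] There are an integer $p\geq1$, a degree function $v$ on $\CC(X)$, and an index $i$ such that $v(x_i)\neq0$ and $v(x_i\circ f^{pn})=\lambda^{pn}v(x_i)$ for all $n\geq0$.
\item[(b)] There are an even integer $j\geq2$ and a nonzero regular $j$-form $\alpha$ on $X$, with logarithmic poles at infinity, such that $f^*\alpha=\lambda^j\alpha$.
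\end{enumerate}
\end{theorem}

For projective $X$, Theorem~\ref{th:regular} is classical, since $\lambda(f)$ is the spectral radius of $f^*$ on the N\'eron--Severi group. The affine plane was treated by C.~Favre and M.~Jonsson \cite{FJ1,FJ2}, and affine surfaces by M.~Abboud \cite{Abboud}. In higher dimension, N.-B.~Dang and C.~Favre \cite{DF} proved that $\lambda(f)$ is algebraic for proper polynomial maps such that $\lambda(f)^2$ exceeds the second dynamical degree, and they raised the problem of passing to other affine varieties. M.~Abboud and J.~Xie \cite{AX} carried their approach over to twisted maps of smooth affine varieties. The weak Perron property was proposed for affine spaces by J.~Blanc and I.~van Santen \cite{BvS}. For the entropy of cluster maps and other maps with the Laurent property, see \cite{FH,IK,Can}. Our results require no inequality between dynamical degrees and no condition on the variety.

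As in \cite{FJ1}, we look for an invariant valuation by means of a fixed point theorem. The resolvent method, used in the manner of \cite{DF}, produces a function $\theta\geq0$ on degree functions which $f$ multiplies by $\lambda$. We apply the Lefschetz theorem to the set $U=\{\theta>0\}$. This gives alternative (a), unless all Lefschetz numbers vanish. They do vanish for the Cayley surface, and this case is the main difficulty.

It is overcome by what we call the Residue Lemma (Theorem~\ref{th:residue}): every reduced cohomology class of $U$ is canonically represented by the residues of a logarithmic form. The lemma is a polyhedral counterpart of the hard Lefschetz theorem of \cite{DPS}. Its proof combines H.~Garland's local-to-global method \cite{Garland} with the Hodge index theorem and A.~Pr\'ekopa's theorem on log-concave functions \cite{Prekopa}.

Section~\ref{sec:residue} contains the Residue Lemma, and Section~\ref{sec:pullback} shows that the forms it provides behave well under rational maps. Theorems~\ref{th:laurent} and~\ref{th:dichotomy} are proved in Section~\ref{sec:laurent}. In Section~\ref{sec:regular} we lift an arbitrary regular map to a Laurent map and obtain Theorem~\ref{th:regular}.

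We expect that for all these maps, $\deg f^n$ is comparable to $n^a\lambda^n$ for some integer $a\geq0$. This question is discussed in \cite{Cantat}, and polynomial upper bounds are given in \cite{Hu}. We do not address it here, nor do we treat higher dynamical degrees.

\section{The Residue Lemma}
\label{sec:residue}

Let $K$ be the function field of a variety of dimension $d$. A \emph{model} of $K$ is a pair $(Y,D)$, where $Y$ is a smooth projective variety with function field $K$, and $D=D_1+\dots+D_N$ is a simple normal crossings divisor such that each $D_I=\bigcap_{i\in I}D_i$ is irreducible or empty. (Here $D_\emptyset=Y$.) We call $I$ a \emph{face} if $D_I\neq\emptyset$, and set
\[
\Delta_I=\{t\in\RR^N_{\geq0}:\supp t\subset I\},\qquad
\Delta=\bigcup_{\text{faces }I}\Delta_I\,.
\]
We write $e_k$ for the basis vectors of $\RR^N$, and $|t|=\sum|t_k|$. The slice $S=\{t\in\Delta:|t|=1\}$ is a finite simplicial complex. A map defined on $\Delta$ is \emph{piecewise linear} if each $\Delta_I$ is a finite union of closed polyhedral cones of dimension $|I|$ on which the map is linear with integer coefficients.

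Each $t\in\Delta_I$ defines a monomial degree function $v_t$. Near any point of $D_I$, take local coordinates $(z,z')$, where $z=(z_i)_{i\in I}$ are equations of the $D_i$. For a function with power series expansion $P=\sum_\beta P_\beta(z')z^\beta$, one has
\[
v_t(P)=\max\{-\langle\beta,t\rangle:P_\beta\neq0\}.
\]
Conversely, a degree function $v$ defines a point $r(v)\in\Delta$ by $r(v)_k=-v(z_k)$, where $z_k$ is a local equation of $D_k$ at the center of $v$. We have $r(v_t)=t$. The following facts are standard; see \cite[Sections~3--4]{JM} for the first two.
\begin{itemize}
\item[(V1)] For $P\in K^\times$, the function $t\mapsto v_t(P)$ is piecewise linear. If $P$ is regular on $Y\setminus D$, it is convex on each $\Delta_I$.
\item[(V2)] If $P$ is regular on $Y\setminus D$, then $v(P)\leq v_{r(v)}(P)$ for every $v$.
\item[(V3)] If moreover $P:Y\to\PP^1$ is a morphism, then equality holds in (V2) whenever $v_{r(v)}(P)>0$. Indeed, $\max(0,v(P))=\sum c_kr(v)_k$, where $\sum c_kD_k$ is the polar divisor of $P$.
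\item[(V4)] Each coordinate of $r(v)$ has the form $\max_av(P_a)-\max_bv(Q_b)$ for fixed finite families $P_a,Q_b\in K^\times$. To see this, write $D_k$ as a difference of very ample divisors.
\end{itemize}

Fix an ample divisor $H$ on $Y$, and let $w_I=D_I\cdot H^{d-|I|}>0$ for each face $I$. Let $\partial_k$ denote the right derivative in the direction $e_k$. We call a function $\theta:\Delta\to\RR$ \emph{nef} if it is positively homogeneous of degree one, is convex and Lipschitz on each $\Delta_I$, and satisfies
\begin{equation}
\label{eq:nef}
\sum_k\partial_k\theta(t)\,\bigl(D_k\cdot D_I\cdot H^{d-|I|-1}\bigr)\geq0
\end{equation}
for each face $I$ with $|I|<d$ and almost all $t\in\Delta_I$. The sum is over all $k$ such that $I\cup k$ is a face, including $k\in I$. For $k\notin I$, the coefficient of $\partial_k\theta$ is $w_{I\cup k}>0$. (The point $\Delta_\emptyset$ has measure $1$.)

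\begin{lemma}
\label{lem:nef}
{\rm(a)} If $P_1,\dots,P_l$ are nonzero regular functions on $Y\setminus D$, then $\max_av_t(P_a)$ is nef.

{\rm(b)} There is a constant $C$, depending only on $(Y,D,H)$, such that every nef function $\theta$ has Lipschitz constant at most $C\max(0,\theta(e_1),\dots,\theta(e_N))$ on each $\Delta_I$.

{\rm(c)} Nonnegative linear combinations of nef functions are nef, and so are finite pointwise limits of sequences of nef functions.
\end{lemma}

Part (b) is a version of the Izumi-type estimate of \cite{BFJ}.

\begin{proof}
(a) Let the coordinates $(t_i)_{i\in I}$ of $t\in\Delta_I$ be linearly independent over $\QQ$, and first let $\theta(t)=v_t(P)$. The maximum defining $v_t(P)$ is attained at a single exponent $\beta$, and $\partial_i\theta(t)=-\beta_i$ for $i\in I$. The leading coefficients $P_\beta$ glue to a rational section of $\OO(-\sum\beta_iD_i)|_{D_I}$. It is regular away from the divisors $D_{I\cup k}$, $k\notin I$, and its order along $D_{I\cup k}$ is $-\partial_k\theta(t)$. Therefore $\sum_k\partial_k\theta(t)D_k|_{D_I}$ is linearly equivalent to an effective divisor, which gives \eqref{eq:nef}. A maximum of several such functions coincides with one of them near $t$ in $\Delta_I$, and its derivatives $\partial_k$, $k\notin I$, are at least as large.

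(b) Let $\mu$ be the maximum in the statement. Convexity and homogeneity give $\partial_k\theta\leq\theta(e_k)\leq\mu$. Suppose by induction that the bound holds on $\Delta_I$, and let $I\cup k$ be a larger face. By \eqref{eq:nef}, $\partial_k\theta\geq-C'\mu$ almost everywhere on $\Delta_I$. Since $\partial_k\theta$ increases in the direction $e_k$, the same is true on $\Delta_{I\cup k}$. This bounds all partial derivatives on the cones of the next dimension.

(c) Let $\theta_n\to\theta$. The $\theta_n$ are uniformly Lipschitz by (b). By convexity, for almost all $t\in\Delta_I$ we have $\partial_i\theta_n(t)\to\partial_i\theta(t)$ for $i\in I$, and $\limsup\partial_k\theta_n(t)\leq\partial_k\theta(t)$ for $k\notin I$. So \eqref{eq:nef} passes to the limit.
\end{proof}

For the rest of this section, $\theta\geq0$ is a nonzero nef function. We set
\[
U=\{t\in\Delta:\theta(t)>0\},\qquad Z=\{t\in S:\theta(t)=0\}.
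\]
Let $\Sigma$ be the subcomplex of $S$ formed by the faces $I$ with $\Delta_I\setminus0\subset U$.

The inclusion $\Sigma\subset U$ is a homotopy equivalence. Indeed, let $\sigma$ be a closed simplex of $S$ containing a point $z\in Z$, and let $\sigma'$ be the union of its facets not containing $z$. Since $\sigma\cap Z$ is convex, projection from $z$ is a deformation retraction of both $\sigma\setminus Z$ and $\partial\sigma\setminus Z$ onto $\sigma'\setminus Z$. Hence $\partial\sigma\setminus Z$ is a deformation retract of $\sigma\setminus Z$, and we can remove such simplices from $S\setminus Z$ in order of decreasing dimension.

Let $j\geq1$. A \emph{$j$-form} on $\Delta$ is an expression $\eta=\sum\eta_I\,dt_I$ with real constant coefficients, summed over the faces of size $j$. We regard $\eta_I$ as an alternating function of ordered tuples, equal to zero on non-faces. The form is \emph{balanced} if for each face $J$ of size $j-1$, the divisor
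\[
R_J=\sum_{k\notin J}\eta_{kJ}\,D_k|_{D_J}
\]
is numerically trivial on $D_J$. Balanced forms are exactly the real systems of residues of logarithmic forms; see Section~\ref{sec:pullback}. For $I\in\Sigma$, put
\[
V_I=\int_{\Delta_I}e^{-\theta}\,dt<\infty .
\]
We call $\eta$ \emph{harmonic} if it is balanced, $\eta_I=0$ for $I\notin\Sigma$, and the cochain $I\mapsto V_I\eta_I$ is a cocycle on $\Sigma$. We write $[\eta]$ for the class of this cocycle in the reduced cohomology $\tilde H^{j-1}(U;\RR)$, and $\HH^j=\HH^j(Y)$ for the space of harmonic $j$-forms.

\begin{theorem}[The Residue Lemma]
\label{th:residue}
For $1\leq j\leq d$, the map $\eta\mapsto[\eta]$ is an isomorphism $\HH^j\to\tilde H^{j-1}(U;\RR)$.
\end{theorem}

\begin{proof}
Give the $(j-1)$-cochains on $\Sigma$ the inner product $\sum_Iw_I\tau_I\tau'_I/V_I$. Let $\eta$ be a form supported on $\Sigma$. The cochain $(V_I\eta_I)$ is orthogonal to all coboundaries if and only if
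\begin{equation}
\label{eq:coclosed}
R_J\cdot H^{d-j}=\sum_{k\notin J}w_{J\cup k}\,\eta_{kJ}=0\quad\text{for all }J.
\end{equation}
Each cohomology class contains exactly one cocycle with this property, and balanced forms satisfy \eqref{eq:coclosed}. So we must prove that if $(V_I\eta_I)$ is a cocycle and \eqref{eq:coclosed} holds, then $\eta$ is balanced. For $j=d$ this is clear, as the $D_J$ are curves. Assume that $j<d$. We need an inequality from convex geometry.

\begin{lemma}
\label{lem:prekopa}
Let $F$ be a finite set with at least two elements, and let $\theta$ be a convex, Lipschitz, homogeneous function on $\RR^F_{\geq0}$ which is positive away from $0$. Define $V_I$ as above for $I\subset F$, and let $W_{k,I}=\int_{\Delta_I}\partial_k\theta\,e^{-\theta}dt$. Then for all $\xi\in\RR^F$,
\begin{equation}
\label{eq:prekopa}
\sum_{i\neq k}\xi_i\xi_kV_{F\setminus\{i,k\}}+\sum_k\xi_k^2\,W_{k,F\setminus k}
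\leq\frac1{V_F}\Bigl(\sum_k\xi_kV_{F\setminus k}\Bigr)^2,
\end{equation}
where the first sum is over ordered pairs.
\end{lemma}

\begin{proof}
Denote the left side by $q(\xi)$, and put $\ell(\xi)=\sum\xi_kV_{F\setminus k}$. By Pr\'ekopa's theorem \cite{Prekopa}, marginals of log-concave functions are log-concave. Hence
\[
\Phi(a)=\int_{\RR^F_{\geq0}}e^{-\theta(a+t)}dt
\]
is log-concave on $\RR^F_{\geq0}$. Now $\Phi(\varepsilon a)$ is the integral of $e^{-\theta}$ over the orthant with the slabs $t_k<\varepsilon a_k$ removed. By dominated convergence, the integral over the $k$th slab is
\[
\varepsilon a_kV_{F\setminus k}-\tfrac12\varepsilon^2a_k^2\,W_{k,F\setminus k}+o(\varepsilon^2).
\]
Over the intersection of two slabs it is $\varepsilon^2a_ia_kV_{F\setminus\{i,k\}}+o(\varepsilon^2)$, and over that of three or more it is $O(\varepsilon^3)$. Inclusion--exclusion gives $\Phi(\varepsilon a)=V_F-\varepsilon\ell(a)+\frac12\varepsilon^2q(a)+o(\varepsilon^2)$, whence
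\[
\log\Phi(\varepsilon a)=\log V_F-\varepsilon\frac{\ell(a)}{V_F}
+\frac{\varepsilon^2}{2V_F}\Bigl(q(a)-\frac{\ell(a)^2}{V_F}\Bigr)+o(\varepsilon^2).
\]
Thus the quadratic form $q-\ell^2/V_F$ is a pointwise limit of concave functions on the orthant. It is therefore negative semidefinite.
\end{proof}

We return to the theorem. Let $F=\{k_0<\dots<k_j\}$ be any face of size $j+1$, not necessarily in $\Sigma$, and put $\xi_{k_a}=(-1)^a\eta_{F\setminus k_a}$. Apply Lemma~\ref{lem:prekopa} to $\theta+\delta|t|$, and let $\delta\downarrow0$. If $\xi_k\neq0$, then $F\setminus k\in\Sigma$. So all integrals that occur in \eqref{eq:prekopa} with nonzero coefficients, except possibly $V_F$, tend to their finite values for $\theta$.

The right side of \eqref{eq:prekopa} tends to $0$. If $F\in\Sigma$, this is the cocycle condition. If $F\notin\Sigma$, then the Lipschitz function $\theta$ vanishes on a ray in $\Delta_F$, and so $V_F\to\infty$. Since $\xi_i\xi_k=-\eta_{iJ}\eta_{kJ}$ for $J=F\setminus\{i,k\}$, we obtain
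\begin{equation}
\label{eq:local}
\sum_{\substack{i,k\in F,\ i\neq k\\J=F\setminus\{i,k\}}}V_J\,\eta_{iJ}\eta_{kJ}
\ \geq\ \sum_{k\in F}\eta_{F\setminus k}^2\,W_{k,F\setminus k}\,.
\end{equation}

For $I\in\Sigma$ and $i\in I$, integration in $t_i$ gives $W_{i,I}=V_{I\setminus i}$. Let $J$ and $I$ run over the members of $\Sigma$ of sizes $j-1$ and $j$, and $F$ over all faces of size $j+1$. Expanding the squares and using \eqref{eq:local}, we find
\begin{align*}
\sum_JV_J\,(R_J^2\cdot H^{d-j-1})
&=\sum_I\eta_I^2\sum_{i\in I}V_{I\setminus i}\,(D_i\cdot D_I\cdot H^{d-j-1})\\
&\qquad+\sum_Fw_F\sum_{\substack{i,k\in F,\ i\neq k\\J=F\setminus\{i,k\}}}V_J\,\eta_{iJ}\eta_{kJ}\\
&\geq\sum_I\eta_I^2\int_{\Delta_I}\sum_k\partial_k\theta\,(D_k\cdot D_I\cdot H^{d-j-1})\,e^{-\theta}dt .
\end{align*}
The last expression is nonnegative by \eqref{eq:nef}. On the other hand, \eqref{eq:coclosed} and the Hodge index theorem on $D_J$ show that $R_J^2\cdot H^{d-j-1}\leq0$, with equality only if $R_J$ is numerically trivial. So equality holds for all $J\in\Sigma$. For $J\notin\Sigma$ we have $R_J=0$. Thus $\eta$ is balanced.
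\end{proof}

\section{Pulling back harmonic forms}
\label{sec:pullback}

A \emph{morphism of models} $g:(Y',D')\to(Y,D)$ is a surjective morphism $Y'\to Y$ with $g^{-1}(D)\subset D'$. It induces an embedding $g^*:K\to K$; if this is the identity, we say that $Y'$ \emph{dominates} $Y$. Writing $g^*D_k=\sum a_{kl}D'_l$, we get a linear map $\bar g=(a_{kl}):\Delta'\to\Delta$ such that
\begin{equation}
\label{eq:gbar}
r(v\circ g^*)=\bar g(r'(v))
\end{equation}
for all $v$. By resolution of singularities, any model is dominated by one on which finitely many given rational maps to projective varieties are morphisms, and whose boundary contains the preimages of finitely many given proper subvarieties.

We will use the following consequence of P.~Deligne's theory \cite[Section~3.2]{Deligne}; see also \cite[Chapters~3--4]{PS}. A global section $\alpha$ of $\Omega^j_Y(\log D)$ has a constant residue along each $D_I$ with $|I|=j$. These residues constitute a $j$-form $\operatorname{Res}\alpha$ on $\Delta$, with complex coefficients. Since $g^*d\log z_k-\sum a_{kl}\,d\log z'_l$ is regular, we have $\operatorname{Res}g^*\alpha=\bar g^*\operatorname{Res}\alpha$.
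\begin{itemize}
\item[(D)] The forms $\operatorname{Res}\alpha$ are exactly the complex balanced $j$-forms. They make up the space $\operatorname{Gr}^W_{2j}H^j(Y\setminus D;\CC)$. Moreover, $\operatorname{Res}$ has a linear right inverse $\eta\mapsto\alpha_\eta$ such that $g^*\alpha_\eta=\alpha_{\bar g^*\eta}$ for all morphisms of models.
\end{itemize}
Indeed, the weight spectral sequence degenerates at $E_2$, so $\operatorname{Gr}^W_{2j}H^j$ is the kernel of the Gysin map $\eta\mapsto([R_J])_J$. The summand $I^{j,j}$ of Deligne's functorial splitting maps isomorphically onto it, and lies in $F^jH^j=H^0(Y,\Omega^j_Y(\log D))$. Note that by (D), $\bar g^*$ takes balanced forms to balanced forms.

\begin{lemma}
\label{lem:skeleta}
Let $(Y,D)$ be a model, and $\psi:K\to K$ an embedding over $\CC$. There is a model such that for every $(Y',D')$ dominating it, the piecewise linear map $\gamma(t)=r'(v_t\circ\psi)$ from $\Delta$ to $\Delta'$ satisfies
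\begin{equation}
\label{eq:skeleta}
v_{\gamma(t)}=v_t\circ\psi,\qquad|\supp\gamma(t)|\leq|\supp t| .
\end{equation}
\end{lemma}

\begin{proof}
The map $\gamma$ is piecewise linear by (V1) and (V4). Fix a face $I$ of size $p$. The total group orders $\prec$ on $\ZZ^I$ with all $e_i\succ0$ form a compact space, in which each condition $\beta\succ0$ is open and closed. Taking the $\prec$-smallest exponent in the expansion along $D_I$ defines a valuation $\nu_\prec:K^\times\to\ZZ^I$ with residue field $\CC(D_I)$. The leading term of a fixed function is locally constant in $\prec$, because a subset of $\ZZ^I_{\geq0}$ has finitely many componentwise minimal elements.

The extension $K/\psi(K)$ is finite. So for $\nu=\nu_\prec\circ\psi$, there are $u_1,\dots,u_p\in K^\times$ with linearly independent values, and $h_1,\dots,h_{d-p}\in K^\times$ of value $0$ with algebraically independent residues. The same functions serve for all nearby orders. By compactness, finitely many functions serve for all $I$ and $\prec$. Let $(Y',D')$ be any model on which all of them are morphisms to $\PP^1$ with zeros and poles in $D'$.

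Let $y$ be the center of $\nu$ on $Y'$, and let $z'_l$, $l\in I'$, be local equations of the components of $D'$ through $y$. The $h_a$ are units at $y$, so $y$ has codimension at most $p$. Each $u_a$ is a unit times a Laurent monomial in the $z'_l$, so the $\nu(z'_l)$ span a group of rank $p$. Hence $|I'|=p$, the point $y$ is the generic point of $D'_{I'}$, and the $\nu(z'_l)$ are linearly independent. Distinct monomials in $z'$ then have distinct values, so $\nu$ is the monomial valuation with these weights.

Given $t\in\Delta_I$, choose $\prec$ refining the preorder defined by $\langle\,\cdot\,,t\rangle$. Then $v_t\circ\psi=-\langle\nu(\,\cdot\,),t\rangle$ is the monomial degree function in $\Delta'_{I'}$ with weights $\langle\nu(z'_l),t\rangle$.
\end{proof}

For a piecewise linear map $\gamma$, an equality $\gamma^*\eta'=\zeta$ will mean equality on each linear piece.

\begin{lemma}
\label{lem:transport}
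Let $\theta$ and $\theta'$ be nonzero nonnegative nef functions on the complexes $\Delta$ and $\Delta'$ of two models. Let $\gamma:\Delta\to\Delta'$ be piecewise linear, with $|\supp\gamma(t)|\leq|\supp t|$ and $\theta'\circ\gamma=\kappa\theta$ for some $\kappa>0$. Suppose that $\eta'$ is a harmonic $j$-form on $\Delta'$, and that $\gamma^*\eta'=\zeta$ for a balanced form $\zeta$. Then $\zeta$ is harmonic, and $[\zeta]=\kappa^j\gamma^*[\eta']$.
\end{lemma}

\begin{proof}
Let $|I|=j$. Each linear piece of $\Delta_I$ is mapped into one cone $\Delta'_{I'}$ with $|I'|\leq j$. If $\zeta_I\neq0$, then $\gamma$ is injective on the piece and $\eta'_{I'}\neq0$. So $I'\in\Sigma'$, and $\theta$ is positive on the piece away from $0$. Thus $\zeta$ is supported on $\Sigma$.

View a reduced $(j-1)$-cycle $\sigma$ of $\Sigma$ as a combination of oriented $j$-dimensional cones. Its image $\gamma_*\sigma$ is the cone over a top-dimensional polyhedral cycle in the $(j-1)$-skeleton of $S'$. It therefore has constant multiplicity on each $j$-dimensional cone $\Delta'_{I'}$. Its support is a closed subset of $U'\cup0$, so this multiplicity vanishes unless $I'\in\Sigma'$. Hence $\gamma_*\sigma$ is a simplicial cycle of $\Sigma'$. By homogeneity,
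\[
\int_\sigma e^{-\theta}\zeta=\kappa^j\int_\sigma e^{-\kappa\theta}\zeta
=\kappa^j\int_{\gamma_*\sigma}e^{-\theta'}\eta'
=\kappa^j\langle\gamma^*[\eta'],\sigma\rangle .
\]
The left side is the value of the cochain $(V_I\zeta_I)$ on $\sigma$. Taking $\sigma$ to be a boundary, we see that this cochain is a cocycle. The same formula then gives its class.
\end{proof}

Now let $\theta\geq0$ be a nonzero function on the set of all degree functions of $K$. On any model, we write $\theta(t)$ for $\theta(v_t)$. Fix a model $(Y,D)$ such that
\begin{align}
\label{eq:hyp1}
&\text{$\theta$ is nef on $(Y,D)$ and on every model dominating it;}\\
\label{eq:hyp2}
&\text{$\theta(v)\leq\theta(r(v))$ for every degree function $v$.}
\end{align}

\begin{proposition}
\label{pr:functorial}
Let $\psi:K\to K$ be an embedding over $\CC$ such that $\theta(v\circ\psi)=\kappa\theta(v)$ for all $v$, where $\kappa>0$. Then the map $G(t)=r(v_t\circ\psi)$ satisfies $\theta\circ G\geq\kappa\theta$, and so preserves $U$. For every $\eta\in\HH^j(Y)$,
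\[
G^*\eta\in\HH^j(Y),\qquad[G^*\eta]=\kappa^jG^*[\eta].
\]
Moreover, there are morphisms of models $\pi,g:Y_1\to Y$, with $\pi^*=\mathrm{id}$ and $g^*=\psi$ on $K$, such that $\bar g^*\eta=\bar\pi^*(G^*\eta)$.
\end{proposition}

\begin{proof}
The inequality follows from \eqref{eq:hyp2}.

Call a dominating model $\pi:Y'\to Y$ a \emph{refinement} if the map $\iota(t)=r'(v_t)$ satisfies \eqref{eq:skeleta} for the identity embedding. Then $\bar\pi\iota=\mathrm{id}$, $\iota(U)\subset U'$, and $\bar\pi(U')\subset U$. We claim that for a refinement,
\begin{equation}
\label{eq:refinement}
\HH^j(Y')=\bar\pi^*\HH^j(Y),\qquad[\bar\pi^*\zeta]=\bar\pi^*[\zeta]\quad\text{for }\zeta\in\HH^j(Y).
\end{equation}

Let $\eta'\in\HH^j(Y')$. If $D'_l\not\subset\pi^{-1}(D)$, then $\bar\pi(e_l)=0$, and $\theta(e_l)=0$ by \eqref{eq:hyp2}. So $\eta'$ involves only components of $\pi^{-1}(D)$, and is balanced for this smaller divisor. By (D), $\eta'$ is the residue of a form $\alpha$ with logarithmic poles along $\pi^{-1}(D)$. Away from codimension two, $\alpha$ is a section of the locally free sheaf $\Omega^j_Y(\log D)$; hence it is a global section. Taking the real parts of its residues on $Y$, we get a balanced form $\zeta$ with $\eta'=\bar\pi^*\zeta$. Then $\iota^*\eta'=\zeta$. By Lemma~\ref{lem:transport}, $\zeta$ is harmonic and $[\zeta]=\iota^*[\eta']$.

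This proves that $\HH^j(Y')\subset\bar\pi^*\HH^j(Y)$. Since $U$ is a retract of $U'$, the Residue Lemma gives $\dim\HH^j(Y')\geq\dim\HH^j(Y)$. So the inclusion is an equality, and $\iota^*$ and $\bar\pi^*$ are mutually inverse on $\tilde H^{j-1}$. This proves \eqref{eq:refinement}.

Choose a refinement $\pi:Y_1\to Y$ on which $\psi$ induces a morphism of models $g:Y_1\to Y$. By Lemma~\ref{lem:skeleta}, there is a refinement $\pi_2:Y_2\to Y$ such that the map $\gamma(t)=r_2(v_t\circ\psi)$ from $\Delta_1$ to $\Delta_2$ satisfies \eqref{eq:skeleta}. Then $\bar\pi_2\gamma=\bar g$ and $\theta\circ\gamma=\kappa\theta$. The form $\bar\pi_2^*\eta$ is harmonic by \eqref{eq:refinement}, and $\gamma^*\bar\pi_2^*\eta=\bar g^*\eta$ is balanced. By Lemma~\ref{lem:transport}, $\bar g^*\eta$ is harmonic, with class $\kappa^j\bar g^*[\eta]$. By \eqref{eq:refinement} again, $\bar g^*\eta=\bar\pi^*\zeta$ for some $\zeta\in\HH^j(Y)$. Finally, apply $\iota^*$, where $\iota:\Delta\to\Delta_1$. Since $\bar g\iota=G$, we get $\zeta=G^*\eta$ and $[\zeta]=\kappa^jG^*[\eta]$.
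\end{proof}

\section{Laurent maps}
\label{sec:laurent}

In this section we prove Theorems~\ref{th:dichotomy} and~\ref{th:laurent}. The set $S\cap U$ need not be compact, so we first adapt the Lefschetz theorem to it.

\begin{lemma}
\label{lem:lefschetz}
Let $\theta\geq0$ be a nonzero nef function on $\Delta$. Let $G:\Delta\to\Delta$ be piecewise linear, with $\theta\circ G\geq\kappa\theta$ for some $\kappa>0$. If the Lefschetz number of $G:U\to U$ is nonzero, then $G(t)=ct$ for some $t\in S$ and $c\geq\kappa$.
\end{lemma}

\begin{proof}
Fix $\delta>0$. For $z\in Z$, let
\[
O_z=\{t\in\RR^N:|t-z|<\delta,\ t_k>0\text{ for all }k\in\supp z\}.
\]
The union $O$ of these open sets contains $\{t\in S:\theta(t)\leq2\varepsilon\}$ for all small $\varepsilon>0$. Fix such an $\varepsilon<\max_S\theta$. Take a smooth partition of unity $(\chi_z)$ on $O$ subordinate to this cover, and put $z(t)=\sum\chi_z(t)z$. The vector field $t-z(t)$ has length less than $\delta$. It is tangent to the hyperplanes $t_k=0$ and $\sum t_k=1$, so its flow preserves the open simplices of~$S$.

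For $t\in S\cap O$, the point $z(t)$ is a convex combination of points of $Z$ in the smallest simplex containing $t$. Hence $\theta(z(t))=0$. By convexity, the right derivative of $\theta$ along the flow is at least $\theta$. So a point with $0<\theta(t)<\varepsilon$ reaches the level $\theta=\varepsilon$ at a time which depends continuously on $t$ and is at most $\log(\varepsilon/\theta(t))$. Stopping the flow at this level, we get a deformation retraction $\rho$ of $S\cap U$ onto $S_\varepsilon=\{t\in S:\theta(t)\geq\varepsilon\}$. In particular, $S_\varepsilon$ is a compact Euclidean neighborhood retract.

Let $\hat G=G/|G|$ on $S\cap U$, and $B=\max_S|G|$. By the Lefschetz theorem \cite[VII.6]{Dold}, $\rho\hat G$ has a fixed point $t\in S_\varepsilon$. We have
\[
\theta(t)\geq\theta(\hat G(t))\geq\kappa\,\theta(t)/|G(t)|\geq\kappa\varepsilon/B .
\]
It follows that $|G(t)|\geq\kappa$ and $|t-\hat G(t)|\leq\delta\log(B/\kappa)$. Let $\delta\to0$, and take a limit point of the points $t$.
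\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:dichotomy}]
Let $K=\CC(X)$ and $\varphi=f^*:K\to K$. Let $A\subset\OO(X)$ be the algebra generated by all $\varphi^nx_i$; then $\varphi(A)\subset A$. Let $b$ be the sum of the Betti numbers $b_j(X)$, and fix an integer $M>\lambda^{bd}$. Choose a model $(Y,D)$ with $Y\setminus D=X$ on which the functions
\begin{equation}
\label{eq:resolved}
x_i^{\pm M}\,\varphi^nx_i\qquad(1\leq i\leq m,\ 0\leq n\leq bd)
\end{equation}
are morphisms to $\PP^1$.

\smallskip
\emph{Step 1: the function $\theta$.} Put
\[
L_n(v)=\max\bigl(0,v(\varphi^nx_1),\dots,v(\varphi^nx_m)\bigr),\qquad d_n=\sum_kL_n(v_{e_k}).
\]
By the Laurent property, the pullback of a hyperplane under the rational map $(1:\varphi^nx_1:\dots:\varphi^nx_m)$ is the divisor $\sum L_n(v_{e_k})D_k$. So $d_n$ and $\deg f^n$ differ by a bounded factor. Hence $\Xi(s)=\sum_nd_ns^{-n}$ is finite for $s>\lambda$, and tends to infinity as $s\downarrow\lambda$. By (V1) and (V2),
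\[
0\leq L_n(v)\leq L_n(v_{r(v)})\leq d_n|r(v)| .
\]
The functions $\theta_s=\Xi(s)^{-1}\sum_ns^{-n}L_n$ are therefore pointwise bounded. They satisfy
\[
\sum_k\theta_s(v_{e_k})=1,\qquad
\theta_s(v\circ\varphi)=s\,\theta_s(v)-s\,L_0(v)/\Xi(s).
\]
Take a sequence of values $s\downarrow\lambda$, and let $\theta$ be the pointwise limit of $\theta_s$ along a nonprincipal ultrafilter. Then $\theta\geq0$ is nonzero, it satisfies \eqref{eq:hyp2}, and
\[
\theta(v\circ\varphi)=\lambda\,\theta(v)\quad\text{for all }v.
\]
On any model dominating $Y$, the $\theta_s$ are nef and uniformly Lipschitz by Lemma~\ref{lem:nef}. So on that model $\theta$ is the limit of a subsequence, and \eqref{eq:hyp1} holds.

We also record a consequence of Lemma~\ref{lem:nef}(b):
\begin{equation}
\label{eq:slopes}
\text{for fixed $P\in K^\times$, the slopes of $t\mapsto v_t(\varphi^nP)$ are $O(d_n)$.}
\end{equation}
Indeed, we may assume that $P$ is a polynomial in the $x_i$. Then $\varphi^nP$ is regular on $X$, with poles of order $O(d_n)$ along $D$.

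\smallskip
\emph{Step 2: Lefschetz numbers.} Let $G_n(t)=r(v_t\circ\varphi^n)$. By Proposition~\ref{pr:functorial} with $\psi=\varphi$, the formula $T\eta=G_1^*\eta$ defines an operator on each $\HH^j$, and
\begin{equation}
\label{eq:T}
\bar g^*\eta=\bar\pi^*T\eta
\end{equation}
on a suitable model $Y_1$. Let $E_n(t)=r_1(v_t\circ\varphi^n)$. By \eqref{eq:gbar}, $G_n=\bar\pi E_n$ and $G_{n+1}=\bar gE_n$. So \eqref{eq:T} gives $G_{n+1}^*\eta=G_n^*T\eta$, and therefore
\begin{equation}
\label{eq:Tn}
G_n^*\eta=T^n\eta .
\end{equation}
Now apply Proposition~\ref{pr:functorial} with $\psi=\varphi^n$, together with the Residue Lemma. We find that the Lefschetz number of $G_n$ on $U$ is
\[
\Lambda_n=1+\sum_{j=1}^d(-1)^{j-1}\tr\bigl((\lambda^{-j}T)^n\,|\,\HH^j\bigr).
\]

Suppose that $T\eta=\lambda^j\eta$ for some even $j$ and some nonzero $\eta\in\HH^j$. Then \eqref{eq:T} and (D) give $f^*\alpha_\eta=\lambda^j\alpha_\eta$, which is alternative (b).

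Suppose that there is no such $\eta$. Then for $n\geq1$ we can write $\Lambda_n=\sum c_\mu\mu^n$, with distinct nonzero numbers $\mu$, and with $c_1\geq1$. There are at most $b$ terms, because $\dim\HH^j\leq b_j(X)$ by (D). By the Vandermonde determinant, $\Lambda_p\neq0$ for some $p$ with $1\leq p\leq b$.

\smallskip
\emph{Step 3: the degree function.} By Lemma~\ref{lem:lefschetz}, $G_p(t)=ct$ for some $t\in S$ and $c\geq\lambda^p$. Let $v=v_t$ and $\psi=\varphi^p$. By (V2),
\begin{equation}
\label{eq:super}
v(\psi P)\leq c\,v(P)\quad\text{for all nonzero }P\in\OO(X).
\end{equation}
The center of $v$ lies outside $X$, so $v(x)\neq0$ for some $x=x_i$. Let $\epsilon=\pm1$ be the sign of $v(x)$. If $\epsilon=-1$, then \eqref{eq:super} gives $|v(\psi^nx)|\geq c^n|v(x)|$, and so $c=\lambda^p$ by \eqref{eq:slopes}. In either case, $M+\epsilon c^n>0$ for $n\leq d$.

We claim that
\begin{equation}
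\label{eq:exact}
v(\psi^nx)=c^nv(x)
\end{equation}
for all $n\geq0$. For $n=1$, apply \eqref{eq:super} to $x$ and $x^{-1}$. Suppose that \eqref{eq:exact} holds for some $n<d$. Then $Q=x^{\epsilon M}\psi^nx$ is one of the functions \eqref{eq:resolved}, and $v(Q)=(M+\epsilon c^n)|v(x)|>0$. By (V3), $v(\psi Q)=c\,v(Q)$, which yields \eqref{eq:exact} for $n+1$. Thus \eqref{eq:exact} holds for $n\leq d$.

To go further, consider the graded algebra
\[
\gr A=\bigoplus_{s\in\RR}\{P\in A:v(P)\leq s\}\big/\{P\in A:v(P)<s\},
\]
where $v(0)=-\infty$. It is a domain. Its transcendence degree is at most $d$, since algebraically independent homogeneous elements lift to algebraically independent elements of $A$. By \eqref{eq:super}, $\psi$ induces an endomorphism $\tilde\psi$ of $\gr A$ which sends degree $s$ to degree $cs$. Equation \eqref{eq:exact} says that the leading term of $x$ is not in $\ker\tilde\psi^n$. The prime ideals $0\subset\ker\tilde\psi\subset\ker\tilde\psi^2\subset\cdots$ have at most $d$ strict inclusions among them, and once two consecutive ones agree, so do all later ones. Hence $\ker\tilde\psi^n=\ker\tilde\psi^d$ for $n\geq d$, and \eqref{eq:exact} holds for all $n$.

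By \eqref{eq:slopes} and \eqref{eq:exact}, $c\leq\lambda^p$. So $c=\lambda^p$, and we have alternative (a).
\end{proof}

\begin{lemma}
\label{lem:perron}
Let $\mu\geq1$, $u\neq0$ and $u_1,\dots,u_l$ be real numbers. Suppose that $\mu^nu=\sum_ka_{n,k}u_k$ for all $n\geq0$, where the $a_{n,k}$ are integers with $\limsup_n|a_{n,k}|^{1/n}\leq\mu$. Then $\mu$ is a weak Perron number, of degree at most $\dim_\QQ\sum\QQ u_k$.
\end{lemma}

\begin{proof}
The group $u\ZZ[\mu]$ lies in the finitely generated group $\sum\ZZ u_k$. So $\mu$ is an algebraic integer, with the stated bound on its degree. Given an embedding $\sigma:\QQ(\mu)\to\CC$, extend $au\mapsto\sigma(a)$ to a $\QQ$-linear map $\tilde\sigma:\RR\to\CC$. Then $\sigma(\mu)^n=\sum a_{n,k}\tilde\sigma(u_k)$, and so $|\sigma(\mu)|\leq\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:laurent}]
Take a polynomial in $x_1,\dots,x_m$ which vanishes on the singular locus of $X$ but not on $X$, and adjoin it as a new invertible coordinate. This replaces $X$ by a smooth open subset, independent of $f$, on which $f$ is still a Laurent map. So we may use the preceding proof and its notation.

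In the case leading to (a), we have $\lambda^{pn}v(x)=v_t(\varphi^{pn}x)$. By \eqref{eq:slopes}, this is an integer combination of the at most $d$ nonzero coordinates of $t$, with coefficients $O(d_{pn})$. By Lemma~\ref{lem:perron}, $\lambda^p$ is a weak Perron number of degree at most $d$.

In the case leading to (b), we have $G_n^*\eta=\lambda^{jn}\eta$ by \eqref{eq:Tn}. Fix $I$ with $\eta_I\neq0$. Then $\lambda^{jn}\eta_I$ is a combination of the numbers $\eta_{I'}$ whose coefficients are $j\times j$ minors of a linear piece of $G_n$. These minors are integers, and they are $O(d_n^j)$ by (V4) and \eqref{eq:slopes}. Balanced forms constitute a space defined over $\QQ$, of dimension at most $b_j(X)$, so the $\eta_{I'}$ span a $\QQ$-vector space of dimension at most $b$. By Lemma~\ref{lem:perron}, $\lambda^j$ is a weak Perron number of degree at most $b$.

A positive root of a weak Perron number is again a weak Perron number. Since $p\leq b$ and $j\leq d$, the degree of $\lambda$ is at most $bd$ in both cases.
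\end{proof}

\begin{remark}
Some power of $\lambda$ has degree at most $\binom d{\lfloor d/2\rfloor}$, whatever the variety $X$ is. This is clear in case (a). In case (b), for each face $F$ let $Q_F$ be the $\QQ$-span of the $\eta_I$ with $I\subset F$; its dimension is at most $\binom dj$. A linear piece of $G_1$ on $\Delta_F$ lands in some $\Delta_{F'}$, and then $\lambda^jQ_F\subset Q_{F'}$. As there are finitely many faces, some nonzero $Q_F$ is stable under multiplication by a positive power of $\lambda$.
\end{remark}

\section{Regular maps}
\label{sec:regular}

We now deduce Theorem~\ref{th:regular} from Theorem~\ref{th:laurent}. We use the product formula \cite{DN,Dang} in the following form. If $\hat f$ lifts $f$ along a dominant rational map, then $\lambda(\hat f)$ is the larger of $\lambda(f)$ and the growth rate of the degrees of $\hat f^n$ on the generic fiber. In particular, $\lambda(\hat f)=\lambda(f)$ when this fiber is finite.

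\begin{lemma}
\label{lem:recognition}
Let $A$ be a subalgebra of a finitely generated algebra $B\subset K$, such that $K$ is finite over the fraction field $K_0$ of $A$. There is a closed subvariety $X_0$ of a torus, with function field $K_0$, such that every embedding $\varphi:K\to K$ over $\CC$ with $\varphi(A)\subset A$ induces a Laurent map of $X_0$ with the same dynamical degree.
\end{lemma}

\begin{proof}
Choose nonzero $x_2,\dots,x_m\in A$ generating the field $K_0$. There is a nonzero $x_1\in\CC[x_2,\dots,x_m]$ such that $R=\CC[x_1^{\pm1},\dots,x_m^{\pm1}]$ is smooth and the generators of $B$ are integral over $R$. Since $R$ is integrally closed, $A\subset B\cap K_0\subset R$. So all $\varphi^nx_i$ lie in $R$, and we can take $X_0=\operatorname{Spec}R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:regular}]
If $X$ is affine, apply Lemma~\ref{lem:recognition} with $A=B=\OO(X)$, and then Theorem~\ref{th:laurent}. The last assertion follows because there are only finitely many algebraic integers of bounded degree with bounded conjugates.

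In general we lift $f$ to a Laurent map by adjoining new variables, as is done with tau functions for integrable maps (cf.\ \cite{HHKQ}). Passing to the normalization, we may assume that $X$ is normal. Let $\lambda=\lambda(f)$, and let $L\in\Pic X$ be very ample. We first show that, after replacing $L$ by a multiple,
\begin{equation}
\label{eq:annihilator}
\begin{gathered}
p(f^*)L=0\ \text{ for some monic }p\in\ZZ[z]\\
\text{whose roots have modulus at most }\lambda .
\end{gathered}
\end{equation}

Let $\tilde X\to X$ be a projective resolution of singularities, and let $Y\supset\tilde X$ be a smooth projective compactification. Then $\Pic X$ embeds in $\Pic\tilde X$, which is a quotient of $\Pic Y$. Let $P^0\subset\Pic X$ consist of the classes coming from $\Pic^0Y$.

Choose a birational morphism $\pi:Y'\to Y$, with $Y'$ smooth projective, such that $g=f\pi:Y'\to Y$ is a morphism. Since $f$ is regular and $\tilde X\to X$ is proper, $g$ maps $\pi^{-1}(\tilde X)$ into $\tilde X$. Therefore $f^*$ preserves $P^0$, and acts on it through the endomorphism $(\pi^*)^{-1}g^*$ of $\Pic^0Y$. This endomorphism is killed by the characteristic polynomial $p_0$ of $f^*$ on $H^1(Y;\ZZ)$. If a holomorphic $1$-form $\alpha\neq0$ satisfies $f^*\alpha=\mu\alpha$, then bounding $i\alpha\wedge\bar\alpha$ by a K\"ahler form gives $|\mu|^{2n}=O(\deg f^n)$. So the roots of $p_0$ have modulus at most $\lambda^{1/2}\leq\lambda$.

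The group $\Pic X/P^0$ embeds in a quotient of $\NS(Y)$, so it is finitely generated. The class $(f^n)^*L$ is represented by an effective divisor on $Y$ of degree $O(\deg f^n)$, and hence has norm $O(\deg f^n)$ in $(\Pic X/P^0)\otimes\RR$. Let $p_1$ be the minimal polynomial of $f^*$ on the span of these classes. It is monic and integral, and its roots have modulus at most $\lambda$. Replacing $L$ by a multiple, we get $p_1(f^*)L\in P^0$. Then $p=p_0p_1$ satisfies \eqref{eq:annihilator}.

Write $(z-1)p(z)=z^aq(z)$, where $q(z)=z^e+q_{e-1}z^{e-1}+\dots+q_0$ and $q_0\neq0$; note that $e\geq1$. Let $\Theta_0$ be a Cartier divisor in the class $(f^a)^*L$, and let $\Theta_i=(f^i)^*\Theta_0$. There is $h\in K=\CC(X)$ with
\[
\Div h=\Theta_e+q_{e-1}\Theta_{e-1}+\dots+q_0\Theta_0 .
\]
Extend $\varphi=f^*$ to an embedding of $\hat K=K(y_0,\dots,y_{e-1})$ into itself by
\[
\varphi y_i=y_{i+1}\quad(i<e-1),\qquad
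\varphi y_{e-1}=h\,y_0^{-q_0}\cdots y_{e-1}^{-q_{e-1}} .
\]
On the generic fiber, the resulting map $\hat f$ is monomial, and its exponent matrix is the companion matrix of $q$. So $\lambda(\hat f)=\lambda$ by the product formula.

For $P\in K^\times$ and $k\in\ZZ^e$, put $\mathcal D(Py^k)=\Div P+\sum k_i\Theta_i$, a divisor on $X$. By construction, $\mathcal D\circ\varphi=f^*\circ\mathcal D$. Hence the algebra $A$ spanned by the elements $Py^k$ with $\mathcal D(Py^k)\geq0$ is stable under $\varphi$. It is contained in the finitely generated algebra $\OO(X^\circ)[y_0^{\pm1},\dots,y_{e-1}^{\pm1}]$, where $X^\circ\subset X$ is a nonempty affine open set disjoint from $\Theta_0,\dots,\Theta_{e-1}$. The fraction field of $A$ contains the ratios of sections of $(f^a)^*L$, and so contains $\varphi^a(K)$. It also contains an element $P_iy_i$ with $P_i\in K^\times$ for each $i$. Thus $\hat K$ is finite over it. By Lemma~\ref{lem:recognition} and Theorem~\ref{th:laurent}, $\lambda$ is a weak Perron number.
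\end{proof}

\end{document}
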